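\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{affi}{Claim}
\newtheorem{ques}{Question}
\newtheorem{exem}{Example}
\newtheorem{defi}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Spec}{Spec}

\title{The group of area-preserving diffeomorphisms\\ of the plane is not perfect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small
\centerline{\bf Abstract}

We study area-preserving diffeomorphisms of open surfaces, with no condition at infinity, and we settle two questions:
\begin{itemize}
\item is every diffeomorphism of $\R^2$ preserving $dx\wedge dy$ a product of commutators of such diffeomorphisms?
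\item on which open surfaces of finite type is every Hamiltonian diffeomorphism a product of commutators in the identity component of the area-preserving group?
\end{itemize}
The first one is the remaining case of a problem which McDuff solved positively in dimension at least three in 1980. Here the answer is negative, even if commutators of area-preserving homeomorphisms are allowed. The answer to the second one is: exactly those with at least two ends, all of infinite area. We also prove that a twist of the plane with monotone angle is a product of commutators if and only if its angle is bounded.
}

\section{Introduction}

\subsection{Area-preserving diffeomorphisms of the plane}

Let $G$ be the group of all $C^\infty$-diffeomorphisms of $\R^2$ which preserve $\omega=dx\wedge dy$. In 1980, D.~McDuff \cite{M} proved that for $n\geq3$ the group of all diffeomorphisms of $\R^n$ preserving a volume form is \emph{perfect}: each element is a product of commutators. This holds whether the total volume is finite or infinite. In dimension two, both cases stayed open for forty years (see \cite[\S1.2.1]{CHS}). D.~Cristofaro-Gardiner, V.~Humili\`ere and S.~Seyfaddini then showed, by means of periodic Floer homology, that the group is not perfect when the area is finite \cite[Corollary 1.9]{CHS}. To our knowledge, the case of the standard plane has remained open:

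\begin{ques} Is $G$ perfect? \end{ques}

Infinite area gives much more room. Every compact set is displaced by a translation, so every compactly supported element is a commutator in $G$, whatever its Calabi invariant. An obstruction can only be read at infinity, where an element of $G$ may distort circles arbitrarily.

We use the coordinates $a=\pi|z|^2$ and $q=\frac1{2\pi}\arg z\in\R/\Z$, so that $\omega=da\wedge dq$.

\begin{defi}
The \emph{twist} associated with a smooth function $h:[0,+\infty)\to\R$ is the element $R_h(z)=e^{2i\pi h'(a)}z$ of $G$. Its \emph{angle} is the function $2\pi h'$.
\end{defi}

\begin{theo}\label{t.plane}
The group $G$ is not perfect, and its abelianization contains a real vector space whose dimension is the continuum. If $R_h$ is a product of commutators, then $h(a)=O(a)$ as $a\to+\infty$.
\end{theo}

For instance, $z\mapsto e^{i|z|^2}z$ is not a product of commutators. The linear rate is the right one:

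\begin{theo}\label{t.twist}
A twist with bounded angle is a product of commutators of $G$. A twist with monotone angle is a product of commutators if and only if its angle is bounded.
\end{theo}

\begin{exem}\label{e.slow}
Take $h'(a)=\varepsilon\log\log(a+e)$, with $\varepsilon>0$. At each point, $DR_h$ is a rotation composed with a shear of size $4\pi a\,h''(a)$, which is at most $4\pi\varepsilon$ and tends to $0$ at infinity. Thus, on the successive fundamental domains of $z\mapsto2z$, the rescaled map $R_h$ gets closer and closer to a rotation. Yet $R_h$ is not a product of commutators.
\end{exem}

The obstruction does not depend on regularity. Let $G^0$ be the group of homeomorphisms of $\R^2$ which preserve the orientation and the Lebesgue measure.

\begin{theo}\label{t.homeo}
If $R_h$ is a product of commutators of $G^0$, then $h(a)=O(a)$. Hence no group lying between $G$ and $G^0$ is perfect.
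\end{theo}

\subsection{Open surfaces of finite type}

From now on, $\Sigma$ is a closed connected oriented surface with a nonempty finite set removed, and $\omega$ is an area form on $\Sigma$. Let $\Symp_0(\Sigma)$ be the group of time-one maps of smooth area-preserving isotopies of $\Sigma$, and $\Ham(\Sigma)$ the subgroup given by Hamiltonian isotopies. No condition is put on supports.

The commutator subgroup of $\Symp_0$ is always contained in $\Ham$. On a closed symplectic manifold, A.~Banyaga \cite{Ba} proved that they are equal and that $\Ham$ is perfect. Here is what remains of these two statements on open surfaces.

\begin{theo}\label{t.surfaces}
\begin{enumerate}
\item The group $\Ham(\Sigma)$ is never perfect.
\item The commutator subgroup of $\Symp_0(\Sigma)$ equals $\Ham(\Sigma)$ if and only if $\Sigma$ has at least two ends and all its ends have infinite area.
\end{enumerate}
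\end{theo}

We do not know whether the group of symplectomorphisms of $\R^{2n}$ is perfect for $n\geq2$; this question is recalled in \cite{Gi}.

\subsection{Delay and fundamental domains}

Our positive results use a construction from the work of \'E.~Farinelli \cite{Far} on conjugacy classes of $C^1$-diffeomorphisms of the interval. She works near a fixed point, one fundamental domain after another. Changes which are negligible in each domain add up to an unbounded lead or \emph{delay}, and the difference between two maps $f,g$ is carried along the domains by the \emph{unitary conjugacy} $g^Nf^{-N}$.

A similar picture holds at an end of a surface. If area can flow through the end, there is an area-preserving translation towards it. The unitary conjugacy then shows that a commutator with the $N$-th power of this translation costs only two commutators, in which the translation itself replaces its power (Lemma~\ref{l.three}). This gives our positive results. If area cannot flow through the end, a delay such as the one of Example~\ref{e.slow} cannot be recovered, and it defines a homomorphism.

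Measuring this delay requires a tool of another nature. We use the Lagrangian spectral invariants of C.~Viterbo \cite{V} and Y.-G.~Oh \cite{O2} for the circles $\{a=c\}$ of the punctured plane. The main estimate, Lemma~\ref{l.bound}, says that they are additive up to an error $c$, \emph{however large the supports are}. For an annulus of finite area, a bound in terms of the total area is known, as a case of Viterbo's conjecture on the spectral norm \cite{KS,Sh}. We need a bound involving the area on one side of the circle only. Its proof deforms the Floer differential, in the manner of P.~Biran and O.~Cornea \cite{BC}. The use of infinite twists as test elements goes back to A.~Fathi, and is central in \cite{CHS}.

\paragraph{Conventions.} We write $[f,g]=fgf^{-1}g^{-1}$. An isotopy $(f^t)_{t\in[0,1]}$ starts at the identity. It is generated by $H$ if its vector field satisfies $\iota_{X_t}\omega=-dH_t$. If $H,K$ generate $f^t,g^t$, then
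\[
H\#K=H_t+K_t\circ(f^t)^{-1}\quad\text{and}\quad \overline H=-H_t\circ f^t
\]
generate $f^tg^t$ and $(f^t)^{-1}$. For an open set $V$, the group $\Ham_c(V)$ consists of the time-one maps of Hamiltonians with compact support in $[0,1]\times V$. We use two classical results.
\begin{itemize}
\item (Banyaga \cite{Ba}) If $V$ is connected and noncompact, $H$ has compact support in $[0,1]\times V$ and $\int_0^1\!\int_V H_t\,\omega\,dt=0$, then the time-one map of $H$ is a product of commutators of $\Ham_c(V)$.
\item (Greene--Shiohama \cite{GS}) Two positive area forms on a connected oriented surface of finite type are related by a diffeomorphism fixing each end, provided that they have the same total area and the same ends of finite area.
\end{itemize}

\section{The delay at an end: proof of Theorem \ref{t.plane}}

\subsection{Statement of the result}

Put $\A=\R^2\setminus\{0\}$ and $L_c=\{a=c\}$. By the theorem of Greene and Shiohama, each end $e$ of $\Sigma$ has a neighbourhood, bounded by a circle, which is identified together with its area form with $\{a>a_0\}\subset\A$ or with $\{0<a<a_0\}\subset\A$. We call it the \emph{collar} of $e$. The notation $c\to e$ means $c\to+\infty$ in the first case and $c\to0$ in the second one.

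Let $\mc E$ be the vector space of germs at $e$ of real functions of $c$, modulo the germs which are $O(1+c)$ as $c\to e$. Let $G_e$ be the group of time-one maps of the area-preserving isotopies whose closed forms $\iota_{X_t}\omega$ are exact on the collar of $e$. Thus $\Ham(\Sigma)\subset G_e\subset\Symp_0(\Sigma)$.

\begin{prop}\label{p.delay}
There is a homomorphism $\Delta:G_e\to\mc E$ with the following property. If $f$ is the time-one map of a Hamiltonian which equals $h(a)$ near $e$, then $\Delta(f)$ is the class of $h$.
\end{prop}

We call $\Delta(f)$ the \emph{delay} of $f$ at $e$.

\begin{proof}[Proof of Theorem \ref{t.plane} by Proposition \ref{p.delay}]
If $f\in G$ fixes $0$, the maps $z\mapsto f(tz)/t$ join it smoothly to $Df(0)\in SL_2(\R)$. Using translations and $H^1(\R^2)=0$, we get $G=\Ham(\R^2)$. So $\Delta$ is defined on $G$, and $\Delta(R_h)=[h]$. Since $\mc E$ is abelian, $\Delta$ vanishes on products of commutators. Finally, $h\mapsto R_h$ is a homomorphism, and the span of the functions $(1+a)^s$, $s>1$, injects into $\mc E$.
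\end{proof}

\begin{proof}[Proof of Theorem \ref{t.surfaces} (first item and necessary condition)]
Every smooth germ $h(a)$ at $e$ extends to a function of $a$ supported in the collar, and the flow of this function is complete. Hence $\Delta$ does not vanish on $\Ham(\Sigma)$: use $a^2$ or $1/a$, according to the area of $e$. This proves the first item.

If the condition of the second item fails, then $\Sigma$ has an end $e$ which has finite area or is the only end. In both cases, one component $W$ of $\Sigma\setminus L_c$ has finite area. For an area-preserving isotopy, the area of $f^t(W)$ is constant, and its derivative is $\pm\int_{f^t(L_c)}\iota_{X_t}\omega$. So $\iota_{X_t}\omega$ has zero period on $L_c$. Therefore $G_e=\Symp_0(\Sigma)$, and $\Delta$ vanishes on its commutator subgroup without vanishing on $\Ham(\Sigma)$.
\end{proof}

\subsection{Spectral invariants of the circles}\label{s.spectral}

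Fix $c>0$. The coordinates $(q,p)=(q,a-c)$ identify $\A$ with the open set $\{p>-c\}$ of $T^*S^1$, and $L_c$ with the zero section. Let $H$ have compact support in $[0,1]\times\A$, with isotopy $f^t$. A \emph{chord} is a path $\gamma(t)=f^t(z)$ with both endpoints on $L_c$. Its action is
\[
\mc A(\gamma)=\int_0^1H_t(\gamma(t))\,dt-\int_\gamma(a-c)\,dq .
\]
The set $\Spec_c(H)$ of these actions is compact and has measure zero.

If $f^1(L_c)$ is transverse to $L_c$, the chords span over $\Z/2$ the Floer complex of $H$ in $T^*S^1$. It is graded, it is filtered by the action, and its homology is $H_*(S^1;\Z/2)$. The action of a chain is the largest action of its chords. Let $\ell^-_c(H)$, resp.\ $\ell_c(H)$, be the smallest action of a cycle representing the nonzero class of degree $0$, resp.\ $1$. These numbers extend by continuity to all $H$, and have the following properties (\cite{O2}; see \cite[\S2]{MVZ}):
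\begin{enumerate}
\item[(P1)] $\ell_c(H)\in\Spec_c(H)$;
\item[(P2)] $\ell_c$ and $\ell_c^-$ are $1$-Lipschitz for the uniform norm;
\item[(P3)] $\ell_c(H\#K)\leq\ell_c(H)+\ell_c(K)$;
\item[(P4)] $\ell_c(\overline H)=-\ell_c^-(H)$.
\end{enumerate}

\begin{lem}\label{l.bound}
For every $H$ with compact support in $[0,1]\times\A$, one has $\ell_c(H)\leq\ell_c^-(H)+c$.
\end{lem}

The proof is postponed to the Annex. Since $H=(H\#K)\#\overline K$, properties (P3), (P4) and Lemma~\ref{l.bound} give
\begin{equation}\label{e.quasi}
\ell_c(H)+\ell_c(K)-c\ \leq\ \ell_c(H\#K)\ \leq\ \ell_c(H)+\ell_c(K).
\end{equation}

The \emph{trace} of a set $C$ under an isotopy $f^t$ is $\{(t,f^t(z))\,;\,t\in[0,1],\ z\in C\}$.

\begin{lem}\label{l.local}
Let $H,K$ have compact support in $[0,1]\times\A$. Assume that $K=H+\kappa(t)$ near the trace of $L_c$ under the isotopy of $H$. Then $\ell_c(K)=\ell_c(H)+\int_0^1\kappa$.
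\end{lem}

\begin{proof}
The Hamiltonians $H^s=(1-s)H+sK$ have the same trajectories starting on $L_c$, so $\Spec_c(H^s)=\Spec_c(H)+s\int\kappa$. By (P1) and (P2), the function $s\mapsto\ell_c(H^s)-s\int\kappa$ is continuous with values in a set of measure zero. Hence it is constant.
\end{proof}

\subsection{Construction of the delay: proof of Proposition \ref{p.delay}}

Let $(f^t)$ be an area-preserving isotopy of $\Sigma$ which has a Hamiltonian $H$ on the collar $U$ of $e$. The map $(t,z)\mapsto f^t(z)$ is proper. So every neighbourhood of $e$ contains the trajectories of all points close enough to $e$.

In particular, for $c$ close to $e$, the trace of $L_c$ is a compact subset of $[0,1]\times U$. Choose $\widetilde H$ with compact support in $[0,1]\times U$, equal to $H$ near this trace, and put $\ell_c(H)=\ell_c(\widetilde H)$. By Lemma~\ref{l.local}, this does not depend on $\widetilde H$. Another choice of $H$ differs by a function of $t$, and changes $\ell_c(H)$ by a constant independent of $c$. So the class
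\[
\Delta\big((f^t)\big)=\big[\,c\mapsto\ell_c(H)\,\big]\in\mc E
\]
depends only on the isotopy.

\begin{affi}
$\Delta((f^tg^t))=\Delta((f^t))+\Delta((g^t))$.
\end{affi}

\begin{proof}
Let $H,K$ be Hamiltonians of $f^t,g^t$ on $U$. Then $H\#K$ is a Hamiltonian of $f^tg^t$ on a smaller collar. For $c$ close to $e$, the compact set $C=\bigcup_sg^s(L_c)$ and all its images $f^t(C)$ lie in that collar. Choose $\widetilde K=K$ near $[0,1]\times C$, and $\widetilde H=H$ near the trace of $C$ under $f^t$. Then $\widetilde H\#\widetilde K=H\#K$ near the trace of $L_c$ under $f^tg^t$. By \eqref{e.quasi},
\[
|\ell_c(H\#K)-\ell_c(H)-\ell_c(K)|\leq c .
\]
This error is zero in $\mc E$.
\end{proof}

The supports of $\widetilde H$ and $\widetilde K$ may grow arbitrarily fast with $c$. This is why the bound in Lemma~\ref{l.bound} must not depend on them.

\begin{affi}
If $f^1=id$, then $\Delta((f^t))=0$.
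\end{affi}

\begin{proof}
For $z$ near $e$, consider the loop $\gamma_z(t)=f^t(z)$ and put
\[
\alpha(z)=\int_0^1H_t(\gamma_z(t))\,dt-\int_{\gamma_z}a\,dq,\qquad k(z)=\int_{\gamma_z}dq\in\Z .
\]
Cartan's formula gives $d\alpha=a\,dq-(f^1)^*(a\,dq)=0$. So $\alpha$ and $k$ are constant near $e$. For $c$ close to $e$, every chord has action $\alpha+kc$. By (P1), $\ell_c(H)=\alpha+kc=O(1+c)$.
\end{proof}

By the two claims, $\Delta$ depends only on $f^1$ and is a homomorphism on $G_e$. Finally, if $H=h(a)$ near $e$, then for $c$ close to $e$ every chord stays on $L_c$ and has action $h(c)$. So $\ell_c(H)=h(c)$. This proves Proposition~\ref{p.delay}.\hfill$\Box$

\section{Pushing along fundamental domains: proof of Theorems \ref{t.twist} and \ref{t.surfaces}}

\subsection{Statement of the result}

\begin{defi}
An open set $U\subset\Sigma$ is a \emph{channel} if there are $S\in\Symp_0(\Sigma)$ and a continuous proper function $\rho:\Sigma\to[0,+\infty)$, positive on $U$, such that:
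\begin{itemize}
\item for all $r\geq0$, the set $U_r=U\cap\{\rho>r\}$ is nonempty and connected, and $S(U_r)\subset U_r$;
\item $\rho\circ S^j\to+\infty$ as $j\to+\infty$, uniformly on compact subsets of $U$.
\end{itemize}
\end{defi}

The half-plane $\{x>0\}$ is a channel of $\R^2$, with $S(z)=z+1$ and $\rho(z)=|z|$. So is every open half-plane.

\begin{prop}\label{p.channel}
Let $f$ be the time-one map of an isotopy generated by a Hamiltonian whose support, possibly noncompact, lies in $[0,1]\times U$, where $U$ is a channel. Then $f$ is a product of six commutators of $\Symp_0(\Sigma)$.
\end{prop}

\begin{proof}[End of the proof of Theorem \ref{t.surfaces} by Proposition \ref{p.channel}]
The classes $[\iota_{X_t}\omega]\in H^1(\Sigma;\R)$ add when isotopies are composed. Hence the commutator of two area-preserving isotopies is Hamiltonian. It remains to prove the reverse inclusion when there are at least two ends, all of infinite area.

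Let $e\neq e'$ be two ends. After shrinking the collars, there is a closed $1$-form equal to $dq$ on the collar of $e$, to $-dq$ on that of $e'$ and to $0$ on the others, because these periods add up to zero. Its $\omega$-dual vector field equals $\partial_a$, $-\partial_a$ and $0$ on these collars, so it is complete. Its time-one map $S$ is $(q,a)\mapsto(q,a+1)$ on the collar of $e$. Taking $\rho=a$ there, we see that each collar is a channel.

Let $H$ generate $f^t$. For each end $e$, choose a function $\chi_e$ supported in its collar and equal to $1$ near $e$, and put $\chi=\sum\chi_e$. The Hamiltonian $\chi H$ equals $H$ outside a compact set, so it generates an isotopy $g^t$. The map $g^1$ is the product of the time-one maps of the $\chi_eH$, to which Proposition~\ref{p.channel} applies.

The isotopy $(g^t)^{-1}f^t$ is generated by $((1-\chi)H_t)\circ g^t$, which has compact support. Compose it with a Hamiltonian isotopy compactly supported in a collar, so that the integral of the Hamiltonian becomes zero. The result is a product of commutators by Banyaga's theorem, and so is the correction by Proposition~\ref{p.channel}.
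\end{proof}

\begin{proof}[Proof of Theorem \ref{t.twist} by Proposition \ref{p.channel}]
Suppose that $h'$ is bounded. A compactly supported Hamiltonian is supported in a half-plane, so we may assume that $h=0$ near $0$. Since $R_h=(R_{h/m})^m$, we may also assume that $|h'|\leq1/100$.

Let $\chi_1+\chi_2+\chi_3=1$ be a partition of unity on $\R/\Z$, each $\chi_j$ being supported in an arc of length $2/5$. For $0\leq j\leq3$, let $F_j^t$ be the flow of $(\chi_1+\dots+\chi_j)(q)\,h(a)$. It satisfies $|\dot a|\leq\mathrm{const}\cdot a$, so it is complete, and $|\dot q|\leq1/100$. Moreover $F_0^1=id$ and $F_3^1=R_h$.

The isotopy $(F^t_{j-1})^{-1}F_j^t$ is generated by $(\chi_jh)\circ F_{j-1}^t$. This Hamiltonian vanishes near the origin and outside a sector of $\frac25+\frac1{50}<\frac12$ of a turn. So it is supported in an open half-plane. By Proposition~\ref{p.channel}, $R_h$ is a product of commutators.

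Conversely, if $h'$ is monotone and unbounded, then $|h(a)|/a\to+\infty$ and Theorem~\ref{t.plane} applies.
\end{proof}

\subsection{Three commutators for a compactly supported piece}

Fix a channel $U$, with its map $S$ and its function $\rho$.

\begin{lem}\label{l.three}
Let $u$ be the time-one map of a Hamiltonian with compact support in $[0,1]\times U_r$ and with zero integral. Then there are $\Phi,P,Q,A,B\in\Ham_c(U_r)$ such that
\[
u=[\Phi,S]\,[P,Q]\,[A,B].
\]
\end{lem}

\begin{proof}
The first step is the displacement argument of Burago, Ivanov and Polterovich \cite{BIP}. By Banyaga's theorem, $u=w_1\cdots w_m$ with $w_i=[\alpha_i,\beta_i]$ and $\alpha_i,\beta_i\in\Ham_c(U_r)$. Let $C\subset U_r$ be a compact set containing all their supports. For $N$ large and $T=S^N$, the sets $T^i(C)$, $i\geq0$, are pairwise disjoint. Write $g^{(i)}=T^igT^{-i}$ and $v_i=w_{i+1}\cdots w_m$, so that $v_0=u$ and $v_m=id$. Put
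\[
\Psi=\prod_{i=0}^{m-1}v_i^{(i)},\qquad A=\prod_{i=1}^m\alpha_i^{(i)},\qquad B=\prod_{i=1}^m\beta_i^{(i)} .
\]
Since $v_iv_{i-1}^{-1}=w_i^{-1}$, we have $[\Psi,T]=u\prod_{i=1}^m(w_i^{-1})^{(i)}$, that is, $u=[\Psi,S^N][A,B]$.

The integer $N$ depends on $u$, and we will have to treat infinitely many maps $u$ with the same $S$. So we cross the $N$ fundamental domains one at a time, with the formula for the unitary conjugacy between $S$ and $\Psi S$. Put $\Psi_j=S^j\Psi S^{-j}$ and
\[
\Phi=(\Psi S)^NS^{-N}=\Psi_0\Psi_1\cdots\Psi_{N-1},\qquad P=\Psi_1\cdots\Psi_{N-1},\qquad Q=\Psi_N .
\]
Then $\Phi=\Psi P$ and $S\Phi S^{-1}=PQ$. Hence
\[
[\Phi,S][P,Q]=\Psi PQ^{-1}P^{-1}\cdot PQP^{-1}Q^{-1}=\Psi Q^{-1}=[\Psi,S^N].
\]
The five maps $\Phi,P,Q,A,B$ belong to $\Ham_c(U_r)$, because $S(U_r)\subset U_r$.
\end{proof}

\subsection{Gluing the pieces: proof of Proposition \ref{p.channel}}\label{s.gluing}

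We use the classical decomposition into even and odd shells, leaving after each piece the room required by Lemma~\ref{l.three}. We construct numbers $r_k\to+\infty$ and isotopies $f_k^t$, generated by Hamiltonians $H^k$ supported in $[0,1]\times U_{r_k}$. We start with $r_0=0$ and with the given isotopy. Step $k$ also produces a map $u_k$ and a compact set $Z_k\subset U_{r_k}$.

At step $k$, choose $r_{k+1}>r_k+1$, larger than the maximum of $\rho$ on $Z_0\cup\dots\cup Z_{k-1}$. Consider the compact sets
\[
C=\{\rho\leq r_{k+1}\},\qquad C'=\bigcup_{s,t\in[0,1]}f_k^s(f_k^t)^{-1}(C).
\]
Let $\chi$ have compact support and equal $1$ near $C'$. Let $b$ be a function with compact support in $U_{r_k}\setminus C'$ such that $K=\chi H^k+b$ has zero integral. Let $u_k^t$ be the isotopy of $K$, and $u_k=u_k^1$. Define
\[
f^t_{k+1}=(u_k^t)^{-1}f_k^t\quad(k\text{ even}),\qquad f_{k+1}^t=f_k^t(u_k^t)^{-1}\quad(k\text{ odd}).
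\]
The corresponding Hamiltonian $H^{k+1}$ is $(H^k_t-K_t)\circ u_k^t$ or $H^k_t-K_t\circ u_k^t\circ(f_k^t)^{-1}$. It is supported in $[0,1]\times U$. It vanishes near $[0,1]\times C$, since $u_k^t=f_k^t$ near $C\cup(f_k^t)^{-1}(C)$ and $K=H^k$ near $C'$. So it is supported in $[0,1]\times U_{r_{k+1}}$.

By Lemma~\ref{l.three}, $u_k=[\Phi_k,S][P_k,Q_k][A_k,B_k]$. Let $Z_k\subset U_{r_k}$ be a compact set containing the supports of Hamiltonians for $\Phi_k$, $S\Phi_kS^{-1}$, $P_k$, $Q_k$, $A_k$ and $B_k$. This ends step $k$.

The family $(Z_k)$ is locally finite, and $Z_j\cap Z_k=\varnothing$ when $|j-k|\geq2$. So $g_0=\prod_{k\text{ even}}u_k$ and $g_1=\prod_{k\text{ odd}}u_k$ are well defined. For all $k$,
\[
f=(u_0u_2\cdots u_{2k-2})\,f_{2k}^1\,(u_{2k-1}\cdots u_3u_1),
\]
and $f^1_{2k}$ is the identity on $\{\rho\leq r_{2k}\}$. Hence $f=g_0g_1$.

Let $\Phi,P,Q,A,B\in\Ham(\Sigma)$ be the products of the $\Phi_k,P_k,Q_k,A_k,B_k$ over even $k$. Since the corresponding $Z_k$ are disjoint, $g_0=[\Phi,S][P,Q][A,B]$. The same argument applies to $g_1$.\hfill$\Box$

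\section{Generalization: proof of Theorem \ref{t.homeo}}

We endow $G^0$ with the Whitney $C^0$-topology, which makes it a topological group. The basic neighbourhoods of $f$ are the sets $\{g\,;\,|g(z)-f(z)|<\varepsilon(z)\text{ for all }z\}$, where $\varepsilon$ is continuous and positive.

\begin{lem}\label{l.bounded}
If $f\in G$ and $\sup|f(z)-z|<+\infty$, then $f$ is a commutator of $G$.
\end{lem}

\begin{lem}\label{l.dense}
The group $G$ is dense in $G^0$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t.homeo} by Lemmas \ref{l.bounded} and \ref{l.dense}]
By Lemma~\ref{l.bounded}, the kernel of $\Delta$ is open in $G$. So $\Delta$ is continuous for the discrete topology on $\mc E$. A continuous homomorphism from a dense subgroup to a discrete group extends to the whole group. Thus $\Delta$ ext ends to $G^0$, and we conclude as for Theorem~\ref{t.plane}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.bounded}]
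Let $M>0$ bound $|f(z)-z|$. Put $T(z)=z+3M$ and $g=fT$. The map $g$ increases $x$ by an amount between $2M$ and $4M$. So it generates a free and proper action of $\Z$, and $\R^2/g$ is an open cylinder.

The strip $[0,M]\times\R$ embeds properly in this cylinder. The line $\{x=0\}$ has intersection number $\pm1$ with a generator of the fundamental group, so the strip joins the two ends. Therefore both ends have infinite area, and by \cite{GS} there is an area-preserving diffeomorphism $\R^2/T\to\R^2/g$. It lifts to $\varphi\in G$ with $\varphi T^{\pm1}\varphi^{-1}=g$. Composing $\varphi$ with $z\mapsto-z$ if necessary, we get $f=[\varphi,T]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.dense}]
We first check that, on any closed round disc $D$, an element $f\in G^0$ agrees with a compactly supported element of $G^0$. By the Schoenflies theorem, $f|_D$ extends to a homeomorphism $\psi$ supported in a larger disc $D'$. On the closed annulus between $\partial D$ and $\partial D'$, the Lebesgue measure and its pull-back by $\psi$ have the same mass. Both have full support, no atom and no mass on the boundary. By the Oxtoby--Ulam theorem (see \cite[\S3]{Fat}), two such measures are related by a homeomorphism of the annulus fixing its boundary pointwise. We correct $\psi$ by this homeomorphism.

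Now we argue as in Section~\ref{s.gluing}. Starting from $f_0=f$, choose at step $k$ a closed disc $D_{k+1}$ centred at $0$, of radius larger than $k$, whose interior contains the previous discs and the supports of $u_0,\dots,u_{k-1}$. Choose a compactly supported $u_k\in G^0$ equal to $f_k$ on $D_{k+1}\cup f_k^{-1}(D_{k+1})$. Put $f_{k+1}=u_k^{-1}f_k$ for even $k$ and $f_{k+1}=f_ku_k^{-1}$ for odd $k$; this map is the identity on $D_{k+1}$. We obtain $f=g_0g_1$, where each $g_i$ is a locally finite product of elements $u_k$ compactly supported in pairwise disjoint bounded open annuli or discs.

By the smoothing theorem of Oh and Sikorav (see \cite{Mu}), a compactly supported area-preserving homeomorphism of an open disc or annulus is a uniform limit of compactly supported area-preserving diffeomorphisms. Approximating each $u_k$ separately, we see that $g_0$ and $g_1$ lie in the closure of $G$. Hence so does $f$.
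\end{proof}

\section{Annex}

\subsection{Statement and structure of the proof}

We prove Lemma~\ref{l.bound}. By (P2), we may assume that $f^1(L_c)$ is transverse to $L_c$. Let $C_*$ be the graded $\Z/2$-vector space spanned by the chords, which are finitely many. Let $\partial_0$ be the Floer differential in $T^*S^1$.

\begin{prop}\label{p.annex}
There is a chain map $\partial_1:(C_*,\partial_0)\to(C_{*+1},\partial_0)$ such that:
\begin{enumerate}
\item $\partial_1$ increases the action by at most $c$;
\item the induced map $H_0(S^1;\Z/2)\to H_1(S^1;\Z/2)$ is nonzero.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Lemma \ref{l.bound} by Proposition \ref{p.annex}]
Let $\xi$ be a cycle of action $\ell_c^-(H)$ representing the nonzero class of degree $0$. Then $\partial_1\xi$ represents the nonzero class of degree $1$, and its action is at most $\ell_c^-(H)+c$.
\end{proof}

To construct $\partial_1$, we fill in the puncture and count the Floer strips which cross it once. The first item comes from the area enclosed by $L_c$. The second one comes from the fact that $L_c$ can be displaced in the plane.

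\subsection{Floer strips in the plane}

Extend $H$ by zero to $\R^2$. Choose a closed annulus $\{\delta\leq a\leq1/\delta\}$ whose interior contains $L_c$ and the supports of the $H_t$, hence all the chords. Let $(J_t)$ be a generic family of $\omega$-compatible complex structures on $\R^2$, standard outside this annulus. A \emph{strip} from a chord $\gamma_-$ to a chord $\gamma_+$ is a finite-energy solution $u:\R\times[0,1]\to\R^2$ of
\[
\partial_su+J_t\big(\partial_tu-X_t(u)\big)=0,\qquad u(\R\times\{0,1\})\subset L_c,\qquad \lim_{s\to\pm\infty}u(s,\cdot)=\gamma_\pm .
\]
Let $k(u)$ be the winding number around $0$ of the boundary of $u$, the two chords included. Denote by $|\gamma|$ the degree of $\gamma$ in $C_*$.

\begin{lem}\label{l.strips}
Every strip $u$ from $\gamma_-$ to $\gamma_+$ satisfies:
\begin{enumerate}
\item $k(u)\geq0$, with equality if and only if $u$ avoids the disc $\{a<\delta\}$;
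\item $\mc A(\gamma_+)\leq\mc A(\gamma_-)+k(u)\,c$;
\item the Fredholm index of $u$ is $|\gamma_-|-|\gamma_+|+2k(u)$.
\end{enumerate}
Moreover, the strips with $k(u)=0$ are exactly the Floer strips in $T^*S^1$, for any compatible extension of $J_t|_{\{a\geq\delta/2\}}$ which is independent of $t$ on $\{p<\delta-c\}$.
\end{lem}

\begin{proof}
Over the regions $\{a<\delta\}$ and $\{a>1/\delta\}$, the map $u$ is holomorphic and proper. Its degree over each of them is thus nonnegative, and vanishes only if $u$ avoids the region. The first degree is $k(u)$, which gives item 1. The second degree is zero, because the image of $u$ is bounded.

In the same way, a strip in $T^*S^1$ avoids the two unbounded components of the complement of the annulus. This gives the last assertion.

The form $a\,dq$ is a smooth primitive of $\omega$ on $\R^2$, and $(a-c)\,dq$ vanishes on $L_c$. By Stokes' formula,
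\[
\int u^*\omega=\int_{\gamma_+}(a-c)\,dq-\int_{\gamma_-}(a-c)\,dq+k(u)\,c .
\]
The equation gives $|\partial_su|^2=\omega(\partial_su,\partial_tu)-dH_t(\partial_su)$. Therefore
\[
0\leq\iint|\partial_su|^2=\mc A(\gamma_-)-\mc A(\gamma_+)+k(u)\,c ,
\]
which is item 2.

The index depends only on the homotopy class of $u$, with its boundary conditions. For a class represented in $\A$, it is $|\gamma_-|-|\gamma_+|$ by definition of the grading. A class with winding number $k$ is obtained from such a class by attaching $k$ times the disc bounded by $L_c$, whose Maslov index is $2$. This gives item 3.
\end{proof}

\subsection{Proof of Proposition \ref{p.annex}}

The circle $L_c$ is a monotone Lagrangian submanifold of $\R^2$, with minimal Maslov number $2$. We use the basic theorem of monotone Floer theory (\cite{O1} with its addendum; see also \cite{BC}). It states that the count modulo $2$ of the strips of index one, up to translation in $s$, defines an endomorphism $\partial$ of $C_*$ with $\partial^2=0$, and that its $\Z/2$-graded homology does not depend on the compactly supported Hamiltonian of $\R^2$. The two contributions of Maslov $2$ discs to $\partial^2$ cancel, because both boundary conditions are $L_c$.

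A cut-off translation displaces $L_c$, so it has no chord. Hence
\begin{equation}\label{e.acyclic}
H(C_*,\partial)=0 .
\end{equation}

Write $\partial=\partial_0+\partial_1+\partial_2+\cdots$, where $\partial_k$ counts the strips with $k(u)=k$. By Lemma~\ref{l.strips}, $\partial_0$ is indeed the differential in $T^*S^1$, and $\partial_k$ has degree $2k-1$ and increases the action by at most $kc$. In particular, the sum is finite. The part of degree $0$ of the identity $\partial^2=0$ is $\partial_0\partial_1+\partial_1\partial_0=0$. So $\partial_1$ is a chain map which satisfies the first item.

For the second item, let $\tau$ be a variable of degree $-2$. Consider $C_*\otimes(\Z/2)[\tau,\tau^{-1}]$ with the differential $\sum_k\tau^k\partial_k$, of degree $-1$. This complex is finite-dimensional in each degree, and it is acyclic by \eqref{e.acyclic}. The filtration by the powers of $\tau$ therefore gives a spectral sequence converging to zero, whose first page is
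\[
H_*(S^1;\Z/2)\otimes(\Z/2)[\tau,\tau^{-1}].
\]
Its $k$-th differential raises the degree in $H_*(S^1;\Z/2)$ by $2k-1$, so it vanishes for $k\geq2$. Hence the first differential is nonzero. It is induced by $\tau\partial_1$, which proves the second item.\hfill$\Box$

\begin{thebibliography}{MVZ}
\small
\bibitem[Ba]{Ba} A.~Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. 53 (1978).
\bibitem[BC]{BC} P.~Biran, O.~Cornea, \emph{Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. 13 (2009).
\bibitem[BIP]{BIP} D.~Burago, S.~Ivanov, L.~Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).
\bibitem[CHS]{CHS} D.~Cristofaro-Gardiner, V.~Humili\`ere, S.~Seyfaddini, \emph{PFH spectral invariants on the two-sphere and the large scale geometry of Hofer's metric}, arXiv:2102.04404.
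\bibitem[Far]{Far} \'E.~Farinelli, \emph{Conjugacy classes of diffeomorphisms of the interval in $C^1$-regularity}, arXiv:1208.4771.
\bibitem[Fat]{Fat} A.~Fathi, \emph{Structure of the group of homeomorphisms preserving a good measure on a compact manifold}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).
\bibitem[Gi]{Gi} J.~Giblin, \emph{Simplicity of $QC(S^n)$ and $LIP(S^n)$}, arXiv:math/0506599.
\bibitem[GS]{GS} R.~Greene, K.~Shiohama, \emph{Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans. Amer. Math. Soc. 255 (1979).
\bibitem[KS]{KS} A.~Kislev, E.~Shelukhin, \emph{Bounds on spectral norms and barcodes}, Geom. Topol. 25 (2021).
\bibitem[M]{M} D.~McDuff, \emph{On the group of volume-preserving diffeomorphisms of $\R^n$}, Trans. Amer. Math. Soc. 261 (1980).
\bibitem[MVZ]{MVZ} A.~Monzner, N.~Vichery, F.~Zapolsky, \emph{Partial quasimorphisms and quasistates on cotangent bundles, and symplectic homogenization}, J. Mod. Dyn. 6 (2012).
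\bibitem[Mu]{Mu} S.~M\"uller, \emph{Uniform approximation of homeomorphisms by diffeomorphisms}, Topology Appl. 178 (2014).
\bibitem[O1]{O1} Y.-G.~Oh, \emph{Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I}, Comm. Pure Appl. Math. 46 (1993); \emph{Addendum}, ibid. 48 (1995).
\bibitem[O2]{O2} Y.-G.~Oh, \emph{Symplectic topology as the geometry of action functional I}, J. Differential Geom. 46 (1997); \emph{II}, Comm. Anal. Geom. 7 (1999).
\bibitem[Sh]{Sh} E.~Shelukhin, \emph{Viterbo conjecture for Zoll symmetric spaces}, Invent. Math. 230 (2022).
\bibitem[V]{V} C.~Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. 292 (1992).
\end{thebibliography}

\end{document}
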